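\documentclass[letterpaper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\lev}{\mathit{level}}
\newcommand{\link}{\mathit{link}}
\newcommand{\jump}{\mathit{jump}}
\newcommand{\done}{\mathit{done}}
\newcommand{\clock}{\mathit{clock}}
\newcommand{\none}{\textsc{None}}
\newcommand{\cone}{\mathrm{cone}}

\title{A Wait-free Version of Brent's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A task graph is a directed acyclic graph of unit tasks, each of which depends on at most two others. By Brent's theorem, $p$ synchronous processors can execute a task graph with $W$ tasks and depth $D$ in $O(W+pD)$ total steps. For asynchronous processes that may crash, the standard method places a wait-free barrier after every parallel step. In the worst case, this multiplies the term $pD$ by $\Omega(\log p)$, however the barrier is implemented.

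We show that this logarithmic factor is not necessary. We give a deterministic, wait-free algorithm, using only reads and writes, that executes any task graph in $O(W+p(D+\log W)\log\log p)$ total steps under every schedule. Every task graph requires $\Omega(W+p(D+\log W))$ steps. Hence the algorithm is within an $O(\log\log p)$ factor of optimal on every graph, and it is optimal when $W\ge p(D+\log W)\log\log p$.

The algorithm lets processes move on while earlier tasks are unfinished. It finds these tasks later using a layered expander whose nodes have interpreted bits, as in Ko's relaxed binary trie.
\end{abstract}

\section{Introduction}

Parallel algorithms are usually designed for processors that run in lockstep. A computation with $W$ unit tasks and depth $D$ can be arranged in at most $W/p+D$ rows of at most $p$ independent tasks, so $p$ synchronous processors execute it in $O(W+pD)$ total steps~\cite{Brent}. A basic problem in fault-tolerant computing is to determine the cost of the same computation when an adversary may delay or crash any process at any time~\cite{KS,KPS,MPS}. A slow process cannot be distinguished from a crashed one, so some tasks must be repeated. The cost is measured by \emph{work}, the total number of steps taken by all processes.

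The standard solution executes one row at a time. Performing a set of independent tasks and learning that all of them have been performed is called the \emph{Write-All} problem. It takes $\Omega(p\log p)$ work for $p$ tasks~\cite{BKRS,MS}, so this solution has logarithmic overhead at best. Kedem, Palem, Raghunathan, and Spirakis~\cite{KPRS} identified the logarithmic obstacle in 1991 and avoided it under probabilistic assumptions about failures. As far as we know, it has remained open whether it can be avoided against a worst-case scheduler, even with randomization. For rows of $p$ tasks, the best published overheads are $O(\log^3p)$ with randomization and $O(\log^7p)$ without~\cite{ABGG}.

\medskip
\textbf{Our contribution:}
We reduce the overhead to $O(\log\log p)$, deterministically. The overhead does not apply to the term $W$.

\begin{theorem}\label{thm:main}
For every task graph with $W$ tasks and depth $D$, and every $p\geq 4$, there is a deterministic, wait-free algorithm for $p$ processes that executes the graph with $O(W+p(D+\log W)\log\log p)$ work. It uses read/write registers of $O(\log(W+p))$ bits.
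\end{theorem}

\begin{corollary}\label{cor:pram}
Consider a deterministic synchronous program with $n$ processors and $S$ steps. Each processor has $O(1)$ words of state. In each step, it computes a new state from its own state and that of one partner. Suppose that either
\begin{enumerate}
\item[(a)] the partners are fixed in advance, or
\item[(b)] each processor computes its partner from its own state, and no two processors choose the same partner in a step.
\end{enumerate}
Then $p$ asynchronous processes, where $4\le p\le n$, can execute the program wait-free with $O(nS+p(S+\log n)\log\log p)$ work.
\end{corollary}

For $S\ge\log n$, the overhead is $O(\log\log n)$ with $n$ processes, and it is constant with $n/\log\log n$ processes. The following lower bounds, which use standard adversary arguments, put these results in context.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(a)] For every task graph, every algorithm has work $\Omega(W+p(D+\log W))$.
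\item[(b)] Suppose the tasks form $S$ rows of $n$ tasks. An algorithm that never performs a task before all earlier rows have been performed has work $\Omega(pS\log n)$.
\end{enumerate}
\end{theorem}

By part (b), no Write-All algorithm applied row by row can achieve Theorem~\ref{thm:main}. Such a simulation is work-optimal only for $p=O(n/\log n)$. By part (a), the only possible asymptotic improvement to Theorem~\ref{thm:main} is the factor $\log\log p$. We do not determine whether that factor is needed. Like the deterministic algorithm of~\cite{ABGG}, ours uses read-only tables whose existence is shown by the probabilistic method. Its constants are large.

\medskip
\textbf{Techniques:}
We replace barriers by a \emph{relaxed barrier}, which costs $O(p)$ steps per round and guarantees only that most of each round is carried out on time. The adversary chooses what is left behind. To recover the omitted tasks, we place a layered expander above them. The set of nodes above an unfinished task grows by a constant factor at each level. Once such nodes form a constant fraction of a layer, the adversary cannot delay all the processes that visit them.

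A process must get from such a node to the task quickly, and a node must stop reporting a task that has been performed. We cannot afford to propagate this information level by level. Here we use the main idea of Ko's relaxed binary trie~\cite{Ko}. A node of that trie does not store its bit. It names a record on which the bit depends, and readers \emph{interpret} the bit from the record, so one write can change the bits of many nodes. In our structure, a node points to its last child that may have unfinished work below it. When a task is finished, all nodes that depend on it become closed without being written.

The adversary can also delay the processes that write these pointers. We therefore treat each pointer as a job and place it in the same expander as the tasks. Pointers and tasks can now block one another. The main part of the proof shows that the blocked jobs carry only a small part of a suitable weight.

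Section~\ref{sec:model} gives the model and Section~\ref{sec:related} discusses related work. Section~\ref{sec:barrier} specifies and implements the relaxed barrier. Section~\ref{sec:alg} presents the full algorithm, proves it correct, and analyzes its work. Section~\ref{sec:conclusion} lists the remaining questions.

\section{Model}\label{sec:model}

There are $p$ processes with distinct identifiers. They communicate through atomic multi-writer registers, which initially contain $\bot$. An \emph{execution} is an arbitrary interleaving of steps of the processes. A process that crashes takes no more steps.

A \emph{task graph} is a directed acyclic graph with $W\ge2$ vertices, called \emph{tasks}, each with at most two immediate predecessors. The number of successors is not restricted. Its \emph{depth} $D$ is the largest number of tasks on a path. A \emph{step} is a read, a write, or \textsc{Perform}$(x)$ for a task $x$. An algorithm \emph{executes} the graph if, in every execution,
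\begin{itemize}
\item a task is performed only after each of its predecessors has been performed, and
\item a process returns only after every task has been performed.
\end{itemize}
A task may be performed more than once. For example, it may compute a function of the outputs of its predecessors and store the result in a register of its own. Repeating it then rewrites the same value.

The \emph{work} of an algorithm is the maximum number of steps in any of its executions. An algorithm with finite work is \emph{wait-free}: each process that keeps taking steps returns. The algorithm may depend on the graph and on $p$, and local computation is not counted. Logarithms are base 2 unless stated otherwise, and $[p]=\{1,\dots,p\}$.

\section{Related Work}\label{sec:related}

We first discuss Write-All, then simulations of parallel programs, and finally the tools that we borrow.

Kanellakis and Shvartsman~\cite{KS} introduced Write-All, and Kedem, Palem, and Spirakis~\cite{KPS} used it to simulate PRAM programs step by step. For asynchronous processes, Buss, Kanellakis, Ragde, and Shvartsman~\cite{BKRS} gave a subquadratic algorithm and an $\Omega(p\log p)$ lower bound. Anderson and Woll~\cite{AW} achieved work $O(mp^{\delta})$ for $m\ge p$ tasks and any constant $\delta>0$. Chlebus and Kowalski~\cite{CK} obtained polylogarithmic overhead using expanding graphs. Alistarh, Bender, Gilbert, and Guerraoui~\cite{ABGG} achieved work $O(m+p\log p\log^2m)$ with randomization against an adaptive adversary, and $O(m+p\log^5m\log^2\max(m,p))$ deterministically. Recently, Fischer and Gelles~\cite{FG} applied task completion to crash-resilient computation in the congested clique.

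More is known when the schedule is independent of the algorithm's random choices. Martel, Park, and Subramonian~\cite{MPS} gave work-optimal PRAM simulations in this setting. Martel and Subramonian~\cite{MS} showed that Write-All on $n$ tasks takes $O(n)$ expected work with up to $n/\log n$ processes, and that this number of processes is optimal. Other randomized simulations have polylogarithmic overhead~\cite{KPRR,AR}, or achieve smaller overhead for programs with large tasks~\cite{AKPR}. The simulation in~\cite{KPRS} executes steps tentatively and audits them from time to time. These simulations handle general PRAM programs, which ours does not. Bender and Phillips~\cite{BP} study task graphs under an oblivious adversary, for schedulers in which a process picks a random ready task. In our model, finding a ready task is the main cost.

Local synchronization~\cite{Awerbuch} and work stealing~\cite{ABP} avoid global barriers. They do not finish the computation if a process crashes while it holds a task.

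Ko~\cite{Ko} introduced interpreted bits to support predecessor queries in a lock-free set. We use that idea, but none of the results of that paper. Our relaxed barrier is related to the sampling clocks of~\cite{KPRR,AR}. We fix its random choices by a union bound, in the spirit of~\cite{AW,ABGG}. Our jump pointers follow Myers~\cite{Myers}. The argument that few nodes have two open children is a weighted, multi-level form of the unique-neighbour argument for expander codes~\cite{SS}. The reduction to bounded out-degree is due to Hoover, Klawe, and Pippenger~\cite{HKP}. We include proofs of everything we use.

\section{Relaxed Barrier}\label{sec:barrier}

In this section, we construct the component that assigns work to processes. It knows nothing about the task graph.

\subsection{Specification}

Fix a constant $0<\varepsilon\le1/2$. A \emph{relaxed barrier} is given a procedure \textsc{Action}$(r,i)$ for each \emph{round} $1\le r\le R$ and each $i\in[p]$. Each process invokes \textsc{Run} at most once, and \textsc{Run} calls these procedures. Every execution must satisfy two properties.
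\begin{enumerate}
\item[RB1] The total number of calls of actions, and of steps outside these calls, is $O(p(R+\log p))$.
\item[RB2] Let $\tau_0$ be the time at which \textsc{Run} is first invoked. If some process returns, then there are times $\tau_0\le\tau_1\le\dots\le\tau_R$ before it returns with the following property. For each round $r$ and all but at most $\varepsilon p$ indices $i$, some call of \textsc{Action}$(r,i)$ starts and ends in $[\tau_{r-1},\tau_r]$.
\end{enumerate}
There may be other calls that are early, late, or never completed.

\subsection{Our Relaxed Barrier Implementation}

Each process has two fixed sequences. Its \emph{action tape} consists of indices in $[p]$. Its \emph{test tape} consists of tuples in $[p]^\gamma$, for a constant $\gamma$. The process keeps a separate position on each tape for each round, initially at the start of the tape.

Let $R'=R+\lceil\log p\rceil$. The actions of rounds after $R$ do nothing. Each round $r\le R'$ has an array $\clock[r]$ of $p$ registers. A process in round $r$ tests whether $\clock[r-1]$ appears to be full. If the test passes, it calls one action and moves forward. Otherwise it moves back.

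\medskip
\begin{algorithmic}[1]
\Procedure{Run}{}
\State $r\gets1$
\While{$r\le R'$}
  \State take the next tuple from the test tape for round $r$
  \If{$r=1$, or $\clock[r-1][j]\ne\bot$ for all $j$ in the tuple}
    \State $i\gets$ the next index from the action tape for round $r$
    \State \Call{Action}{$r,i$}
    \State $\clock[r][i]\gets1$; \ $r\gets r+1$
  \Else\ $r\gets r-1$
  \EndIf
\EndWhile
\EndProcedure
\end{algorithmic}
\medskip

A \emph{$k$-selection} from the action tapes, or from the test tapes, consists of one prefix of each process's tape, with total length $k$. The entries used in one round always form a selection, whatever the schedule. A tuple is \emph{inside} $C\subseteq[p]$ if all its components belong to $C$.

\begin{lemma}\label{lem:tapes}
There are positive integers $a_1,\gamma,a_2,a_3$, depending only on $\varepsilon$ and with $a_3>2a_2+4$, such that for every $p$ there are tapes with the following properties.
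\begin{enumerate}
\item[T1] Every $a_1p$-selection of indices contains at least $(1-\varepsilon/2)p$ distinct indices.
\item[T2] If $|C|<(1-\varepsilon/2)p$, every $(a_1+2)p$-selection of tuples has fewer than $\varepsilon p/2$ tuples inside $C$.
\item[T3] Every $a_2p$-selection of indices contains at least $(1-\frac1{100\gamma})p$ distinct indices.
\item[T4] If $|C|\ge(1-\frac1{100\gamma})p$, every $2a_3p$-selection of tuples has fewer than $a_3p/2$ tuples not inside $C$.
\item[T5] If $1\le|C|=x\le p/4$, every $2x$-selection of tuples has at most $x/2$ tuples inside $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all entries independently and uniformly. There are at most $\binom{k+p}{p}$ ways to choose the prefix lengths of a $k$-selection. This is at most $(e(a+1))^p$ for $k=ap$, and at most $(ep/x)^{2x}$ for $k=2x\le p$. Take a union bound over the prefix lengths, the set $C$, and the positions of the offending tuples. For T1 and T3, the set $C$ is a set that is too small and contains all the selected indices. The probabilities of failure are at most
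\begin{align*}
\text{T1:}\quad&\bigl(2e(a_1+1)(1-\varepsilon/2)^{a_1}\bigr)^p,\\
\text{T2:}\quad&\bigl(2e(a_1+3)\,2^{a_1+2}(1-\varepsilon/2)^{\gamma\varepsilon/2}\bigr)^p,\\
\text{T3:}\quad&\bigl(2e(a_2+1)(1-\tfrac1{100\gamma})^{a_2}\bigr)^p,\\
\text{T4:}\quad&\bigl(2e(2a_3+1)\,2^{2a_3}\,100^{-a_3/2}\bigr)^p,\\
\text{T5:}\quad&\sum_{1\le x\le p/4}(ep/x)^{3x}\,2^{2x}(x/p)^{\gamma x/2}\ \le\ \sum_{x\ge1}\bigl(4e^3\,4^{3-\gamma/2}\bigr)^x\qquad(\gamma\ge6).
\end{align*}
Choosing $a_1,\gamma,a_2,a_3$ sufficiently large, in this order, makes each bound less than $1/5$.
\end{proof}

We fix such tapes. Properties T2, T4, and T5 also hold for shorter selections, since a selection can be extended.

\subsection{Proof of Correctness}

Let $\pi_r$ be the number of tests that have passed in round $r$ so far. Call an action call \emph{complete} once the write to $\clock$ that follows it has occurred. At least $\pi_r-p$ calls in round $r$ are complete, and their indices form a selection.

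For each process, passes in round $r$ alternate with failures in round $r+1$, starting with a pass. A test in round $r+1$ follows either a pass in round $r$ or a failure in round $r+2$. Hence, at all times,
\begin{equation}\label{eq:tests}
\text{at most $\pi_r+\pi_{r+1}$ tests have started in round $r+1$.}
\end{equation}

\begin{lemma}\label{lem:rb1}
At all times, $\pi_r<a_3p$ for every $r$. Consequently, RB1 holds.
\end{lemma}

\begin{proof}
Suppose not, and consider the first time at which some $\pi_r$ equals $a_3p$. Each process passes round $R'$ at most once, so $r<R'$. Let $\sigma$ be the earlier time at which the number of complete calls in round $r$ reached $a_2p$. Let $C$ be the set of entries of $\clock[r]$ written by time $\sigma$. By T3, $|C|\ge(1-\frac1{100\gamma})p$.

We count the failed tests in round $r+1$. At time $\sigma$, we had $\pi_r\le(a_2+1)p$. By alternation, at most $(a_2+1)p$ of the failed tests started before $\sigma$. A test that starts after $\sigma$ fails only if its tuple is not inside $C$. By \eqref{eq:tests} and T4, there are fewer than $a_3p/2$ such tests. By alternation again, $\pi_r$ exceeds the number of failures by at most $p$. So $a_3p\le(a_2+2)p+a_3p/2$, contradicting $a_3>2a_2+4$.

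By \eqref{eq:tests}, each round has $O(p)$ tests, and each test takes at most $\gamma$ steps.
\end{proof}

\begin{lemma}\label{lem:rb2}
RB2 holds.
\end{lemma}

\begin{proof}
For $r\ge1$, let $\tau_r$ be the first time at which at least $(1-\varepsilon/2)p$ entries of $\clock[r]$ have been written, or $\infty$ if there is no such time.

We first show that $\pi_{r+1}<\varepsilon p/2$ before $\tau_r$. Before $\tau_r$, T1 implies that $\pi_r\le(a_1+1)p$. Suppose $\pi_{r+1}$ reaches $\lceil\varepsilon p/2\rceil\le p$ before $\tau_r$. At that time, at most $(a_1+2)p$ tests have started in round $r+1$, by \eqref{eq:tests}. The tuples of the tests that passed are inside the set of written entries of $\clock[r]$. This contradicts T2.

Therefore, if $\tau_{r+1}$ is finite, then $\tau_r<\tau_{r+1}$. Moreover, fewer than $\varepsilon p/2$ of the entries of $\clock[r+1]$ written by time $\tau_{r+1}$ are due to calls that started before $\tau_r$. So at least $(1-\varepsilon)p$ actions of round $r+1$ have a call within $[\tau_r,\tau_{r+1}]$. For round 1, the corresponding claim follows from the definition of $\tau_1$.

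It remains to show that no process returns before $\tau_R$. Consider any time before $\tau_R$. Then $\pi_{R+1}<p/4$. We claim that $\pi_r=x\le p/4$ implies $\pi_{r+1}\le x/2$. If $x=0$, no test in round $r+1$ can pass. Otherwise, suppose $\pi_{r+1}$ reached $\lfloor x/2\rfloor+1\le x$. At that time, at most $2x$ tests had started in round $r+1$, and at most $x$ entries of $\clock[r]$ had been written. This contradicts T5. Applying the claim $\lceil\log p\rceil-1$ times gives $\pi_{R'}=0$.
\end{proof}

\section{Wait-free Execution of a Task Graph}\label{sec:alg}

Assume $p\ge4$. Let $L=\lceil\log p\rceil$ and $T=4L$. Let $h$ be the least power of two with $2^h>T$, and let $\ell=\log h$. Then $h\ge4$ and $h=\Theta(\log\log p)$.

A \emph{slab} is a set of tasks arranged in at most $L$ rows of at most $ph$ tasks, such that each task has at most two successors and every edge within the slab leads to a later row. Predecessors outside the slab are assumed to be finished, in the sense defined below, before any process starts the slab. Most of this section proves the following lemma. Section~\ref{sec:work} derives the main results from it.

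\begin{lemma}\label{lem:slab}
A slab can be executed with $O(phL)$ work.
\end{lemma}

We use the constants
\[
d=512,\quad c=14d,\quad \alpha=10^{-6},\quad \eta=\frac{\alpha}{6d},\quad \varepsilon=\frac{\eta}{100},\quad K=\Bigl\lceil\frac{200(c+2)}{\eta}\Bigr\rceil .
\]
We also let $\lambda=\lceil\log_dh\rceil+1$, so that $dh\le d^\lambda\le d^2h$ and $\lambda+1\le h$.

\subsection{High-level Algorithm Description}

\subsubsection*{The Data Structure}

There is a \emph{layer} $X=(t,j)$ for each \emph{level} $1\le t\le T$ and each \emph{tier} $0\le j\le\ell$. Its \emph{width} is $n_X=ph/2^j$. For $t<T$, layer $(t,j)$ \emph{feeds} layer $(t+1,\min(j+1,\ell))$. A layer, and each item in it, is \emph{upstream} of $X$ if the layer leads to $X$ by one or more feeding steps. Tier $\ell$ is called the \emph{spine}. Each row enters at tier 0 and passes through layers of decreasing width until it joins the spine. The wide tiers handle most tasks at constant cost per task. The spine handles the few that remain.

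A layer contains \emph{items}, each of which is a \emph{node} or a \emph{job}.
\begin{itemize}
\item Layer $(2i,0)$ contains the tasks of row $i$, and the other layers of tier 0 are empty. Each task $x$ is a job, with a register $\done[x]$.
\item Each layer $X$ of tier at least 1 contains $n_X$ nodes. Each node $u$ has registers $\link[u]$ and $\jump[u]$. The layer of $u$ also contains a separate item, the \emph{link job} of $u$, whose register is $\link[u]$.
\item If $u$ is a node of layer $(t,\ell)$ and $t+\lambda\le T$, then layer $(t+\lambda,\ell)$ contains the \emph{jump job} of $u$, whose register is $\jump[u]$. All other $\jump$ registers remain $\bot$.
\end{itemize}
A layer $X$ has at most $3n_X$ items, and the layers that feed $X$ have at most $7n_X$ items in total.

Every item of level less than $T$ has $d$ edges to nodes of the layer that its own layer feeds. Parallel edges are allowed. The item is a \emph{child} of these nodes. At most $c$ edges enter each node, and jobs have no children. These edges are chosen in Section~\ref{sec:expansion} and are unrelated to the edges of the task graph. The words \emph{path}, \emph{above}, and \emph{below} refer to them, and every item counts as being above and below itself.

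A job is \emph{finished} if its register is not $\bot$. A node $u$ is \emph{blank} if $\link[u]=\bot$. A \emph{defect} is an unfinished job or a blank node. An item is \emph{open} if there is a defect below it, and \emph{closed} otherwise. No process writes $\bot$, so the set of defects only shrinks.

\subsubsection*{Links and Jumps}

Whether a node is open is its interpreted bit. This bit is not stored. Once all children of $u$ except one are closed, the link job of $u$ can make $\link[u]$ point to that child. If all children are closed, it can write the special value $\none$. A process interprets the bit of $u$ by following pointers from $u$.

Jumps shorten these walks in the spine. Number the vertices of a perfect binary tree with $2^h-1\ge T$ vertices in postorder, starting from 1. Define $g(t)$ so that the subtree of vertex $t$ is the interval $(g(t),t]$. The jump of a spine node at level $t$ records the result of following pointers down to level $g(t)$.

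\subsubsection*{Stages}

The processes run one relaxed barrier with $R=12T$ rounds. Rounds $12(t-1)+1,\dots,12t$ form \emph{stage} $t$. The items of each layer $X$ are split into $p$ \emph{bundles} of at most $3n_X/p$ items. In each round $r$ of stage $t$, \textsc{Action}$(r,i)$ calls \textsc{Visit}$(v)$ for every item $v$ in the $i$th bundle of every layer of level $t$. A visit makes a bounded search for jobs below $v$ and attempts those that it finds.

\subsection{Detailed Algorithm and Pseudocode}

\textsc{Walk}$(y,s)$ follows pointers from $y$ while it is at a node of level greater than $s$. Following one pointer is a \emph{move}. A walk is \emph{cut off} if it makes $Kh$ moves.

\medskip
\begin{algorithmic}[1]
\Procedure{Walk}{$y,s$}
\For{at most $Kh$ iterations}
  \If{$y$ is not a node, or $\lev(y)\le s$} \Return $y$ \EndIf
  \State $z\gets\jump[y]$
  \If{$z=\bot$} $z\gets\link[y]$ \EndIf
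  \If{$z=\bot$} \Return $y$ \EndIf
  \State $y\gets z$
\EndFor
\State \Return $y$
\EndProcedure
\Statex
\Procedure{Attempt}{$x$}
\If{$x$ is a task}
  \If{$\done[y]\ne\bot$ for each predecessor $y$ of $x$}
    \State \Call{Perform}{$x$}; \ $\done[x]\gets1$
  \EndIf
\ElsIf{$x$ is the link job of $u$}
  \State $Z\gets\emptyset$
  \For{each child $y$ of $u$}
    \State $z\gets$ \Call{Walk}{$y,0$}
    \If{$z$ is a node or an unfinished job} $Z\gets Z\cup\{y\}$ \EndIf
  \EndFor
  \If{$Z=\emptyset$} $\link[u]\gets\none$ \EndIf
  \If{$Z$ has exactly one element $y$} $\link[u]\gets y$ \EndIf
\Else \Comment{$x$ is the jump job of a node $u$}
  \State $s\gets g(\lev(u))$; \ $z\gets$ \Call{Walk}{$u,s$}
  \If{$z$ is not a node, or $\lev(z)\le s$} $\jump[u]\gets z$ \EndIf
\EndIf
\EndProcedure
\Statex
\Procedure{Visit}{$v$}
\State create a local stack containing $v$
\For{at most $K$ iterations, while the stack is not empty}
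  \State pop $y$; \ $z\gets$ \Call{Walk}{$y,0$}
  \If{$z$ is a job} \Call{Attempt}{$z$} \EndIf
  \If{$z$ is a node} push each child of $z$ \EndIf
\EndFor
\EndProcedure
\end{algorithmic}

\subsection{Proof of Correctness}

By the test in \textsc{Attempt}, a task is performed only after its predecessors. We must show that all tasks are finished when a process returns from \textsc{Run}. We first choose the edges, then prove properties of the pointers, and then measure the progress made in one round.

\subsubsection{Properties of the Edges}\label{sec:expansion}

Let $X$ be a layer of level $t$. An item $y$ that is in $X$ or upstream of $X$ has \emph{weight} $w_X(y)=d^{\,t-\lev(y)}$. This is the number of paths from $y$ up to $X$. The weight of a set is the sum of the weights of its items. Let $\cone(A)$ be the set of items above some item of $A$.

\begin{lemma}\label{lem:expand}
The edges can be chosen so that the following holds for every layer $X$ and every set $A$ of items upstream of $X$ with $w_X(A)\le\alpha n_X$.
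\begin{enumerate}
\item[(a)] The nodes in or upstream of $X$ that have two distinct children in $\cone(A)$ have total weight at most $w_X(A)/20$.
\item[(b)] If $A$ contains only jobs, then $\cone(A)$ contains at least $w_X(A)/2$ nodes of $X$.
\end{enumerate}
\end{lemma}

It would not be enough for each layer separately to be a good expander, since a constant loss per level would accumulate. The proof instead charges the losses to the items of $A$.

\begin{proof}
Let $\kappa_Y(A)$ be the number of edges from $\cone(A)$ into a layer $Y$, minus the number of distinct nodes that these edges enter. For $y$ upstream of $Y$, let $r_Y(y)\geq1$ be the difference between their levels. We choose the edges into each layer $Y$, in order of level, so that every nonempty $A$ upstream of $Y$ with $w_Y(A)\le\alpha n_Y$ satisfies
\begin{equation}\label{eq:collisions}
\kappa_Y(A)\le 6\sum_{y\in A}r_Y(y)+2e\,w_Y(A)\sqrt{w_Y(A)/n_Y}.
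\end{equation}

Suppose the edges into all lower levels are fixed, and write $n=n_Y$. Give each node of $Y$ exactly $c$ slots. Assign the at most $7dn=cn/2$ incoming edges to slots by a uniformly random injection.

Fix $A$, and let $x=w_Y(A)$, $q=x/n$, and $z=x\sqrt q$. At most $x$ edges enter $Y$ from $\cone(A)$. Reveal their slots one at a time. Each enters a node entered by an earlier one with conditional probability at most $xc/(cn/2)=2q$. So, for every integer $k\ge2ez$,
\[
\Pr[\kappa_Y(A)\ge k]\le\binom xk(2q)^k\le(2exq/k)^k\le q^{k/2}.
\]
Since $q\le1/e$, the set $A$ violates \eqref{eq:collisions} with probability at most $e^{-z}\prod_{y\in A}q^{3r_Y(y)}$.

At most $6\cdot2^rn$ items have $r_Y(y)=r$, and $\sum_{r\ge1}6\cdot2^rnq^{3r}\le24nq^3=24z^2/n\le z/2$. Summing over all nonempty sets $A$ of weight $x$, the probability of a violation is at most
\[
e^{-z}\Bigl(\prod_y\bigl(1+q^{3r_Y(y)}\bigr)-1\Bigr)
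\le e^{-z}\bigl(e^{24z^2/n}-1\bigr)
\le\frac{24z^2e^{-z/2}}{n}\le\frac{52}{n}.
\]
There are at most $\alpha n$ possible values of $x$, and $52\alpha<1$. So a suitable choice of edges into $Y$ exists.

Now let $X$ and $A$ be as in the statement. Consider a layer $Y$ that equals $X$ or is upstream of $X$, and is $i_Y$ levels lower. Let $A_Y$ be the part of $A$ upstream of $Y$. Then $\kappa_Y(A)=\kappa_Y(A_Y)$. Since $n_Y\ge n_X$, we have $w_Y(A_Y)/n_Y\le\alpha d^{-i_Y}$. Apply \eqref{eq:collisions} to each nonempty $A_Y$ and group the terms by the item $y\in A$. Each item is upstream of just one layer at each higher level, so
\[
\sum_Yd^{\,i_Y}\kappa_Y(A)
\le\sum_{y\in A}w_X(y)\Bigl(6\sum_{r\ge1}rd^{-r}+2e\sqrt\alpha\sum_{i\ge0}d^{-i/2}\Bigr)
\le\Bigl(\frac{12}d+4e\sqrt\alpha\Bigr)w_X(A)\le\frac{w_X(A)}{20}.
\]

A node of $Y$ with two children in $\cone(A)$ has weight $d^{\,i_Y}$ and contributes at least 1 to $\kappa_Y(A)$. This proves (a). If $A$ contains only jobs, then
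\[
|\cone(A)\cap Y|=|A\cap Y|+d\sum_{Y'\text{ feeds }Y}|\cone(A)\cap Y'|-\kappa_Y(A).
\]
Unrolling this gives $|\cone(A)\cap X|=w_X(A)-\sum_Yd^{\,i_Y}\kappa_Y(A)$, which proves (b).
\end{proof}

\subsubsection{Properties of the Pointers}

A register may be overwritten by a process that was delayed for a long time. The next lemma shows that every value ever written remains usable. We regard nothing as being below $\none$.

\begin{lemma}\label{lem:sound}
Suppose $z$ is written to $\link[u]$ or $\jump[u]$. Then $z$ is $\none$ or is strictly below $u$. From that time on, every defect below $u$ is below $z$. If $z$ is a node written to $\jump[u]$, then $\lev(z)=g(\lev(u))$.
\end{lemma}

\begin{proof}
The proof is by induction on the sequence of writes. The induction hypothesis implies that, once a walk from $y$ has returned $z'$, every defect below $y$ is below $z'$.

Consider a write to $\link[u]$. For each child $y\notin Z$, the walk from $y$ returned $\none$ or a job that was then seen to be finished. Hence $y$ is closed. After the write, $u$ is not blank. So all defects below $u$ are below the value written.

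Consider a write to $\jump[u]$, where $u$ has level $t$. The value was returned by a walk from $u$ that made at least one move, so the first two claims follow from the induction hypothesis. Subtrees are nested, so $g(a)\ge g(t)$ for every $a\in(g(t),t]$. A move from a node of level $a$ to another node reaches level $a-1$ or $g(a)$. Thus the walk cannot reach a node of level less than $g(t)$.
\end{proof}

\begin{lemma}\label{lem:walk}
\begin{enumerate}
\item[(a)] Each level belongs to at most $h$ of the intervals $(g(a),a]$.
\item[(b)] A walk that reads $\jump[y]=\bot$ at $k$ spine nodes makes at most $2h+2k$ moves.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex of the binary tree has at most $h$ ancestors, including itself. This proves (a).

Let $\varphi(0)=0$ and $\varphi(t)=\varphi(g(t))+1$. If $g(t)\ne0$, then $g(t)$ is the left sibling of the lowest ancestor of $t$, possibly $t$ itself, that is a right child. Hence the vertices $g(t),g(g(t)),\dots$ have strictly increasing heights, and none is the root. So $\varphi(t)\le h$. If $t$ is a leaf, then $g(t)=t-1$. Otherwise $t-1$ is the right child of $t$, and $g(g(t-1))=g(t)$. In both cases, $\varphi(t-1)\le\varphi(t)+1$.

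By Lemma~\ref{lem:sound}, a jump to a node decreases $\varphi$ by 1. A link to a node increases it by at most 1. So the walk follows at most $k$ links and at most $h+k+1$ jumps from spine nodes. After leaving the spine, each move lowers the tier, so there are at most $\ell\le h-1$ further moves.
\end{proof}

\subsubsection{Progress in One Round}

For a layer $X$, let $P_X(\tau)$ be the total weight $w_X$ of the jobs upstream of $X$ that are unfinished at time $\tau$. Let $\Phi_X(\tau)$ be $P_X(\tau)$ plus the number of unfinished jobs in $X$. Neither quantity increases with time.

\begin{lemma}\label{lem:round}
Let $[\tau,\tau']$ be the interval that RB2 gives for a round of stage $t$. Suppose $P_Y(\tau)\le\alpha n_Y/2$ for every layer $Y$ of level $t$. Then every layer $X$ of level $t$ satisfies
\[
\Phi_X(\tau')\le P_X(\tau)/2+\eta n_X/4 .
\]
\end{lemma}

\begin{proof}
Write $n=n_X$, $w=w_X$, and $P=P_X(\tau)$. Unless stated otherwise, the words open, closed, blank, and unfinished refer to time $\tau$.

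Let $B$ be the set of blank nodes upstream of $X$. Each has an unfinished link job of the same weight, so $w(B)\le P\le n$. Let $M$ be the set of spine nodes upstream of $X$ that have level less than $t-\lambda$ and whose $\jump$ register is $\bot$ at time $\tau$. Their jump jobs are unfinished and upstream of $X$, so
\[
w(M)\le d^\lambda P\le d^2h\alpha n/2\le hn .
\]

For an item $y$ in or upstream of $X$, let $\mu_s(y)$ be the number of paths to $y$ from nodes of $M$ of level greater than $s$. Say that $y$ is \emph{$s$-heavy} if $\mu_s(y)>Kh/4$. Consider a call \textsc{Walk}$(y',s)$ that starts after $\tau$, where $y'$ is below $y$. It reads $\jump=\bot$ at no more than $\mu_s(y)+\lambda+1$ spine nodes. If $y$ is not $s$-heavy, then Lemma~\ref{lem:walk}(b) shows that it makes at most $4h+Kh/2<Kh$ moves. So it is not cut off.

\medskip
\noindent\emph{Jobs for which an attempt may fail.}
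Call an unfinished job in or upstream of $X$ \emph{blocked} if it is of one of the following five kinds. We bound the total weight of each kind.

\begin{enumerate}
\item \emph{A task $x$ with an unfinished predecessor $y$.}
The level of $y$ is at least two less than that of $x$. So $y$ is upstream of a layer $Y$ of level $t$ whose tier is at least that of $X$, and $w(x)\le w_Y(y)/d^2$. The widths of these layers sum to at most $2n$, and each task has at most two successors. The total weight is at most $(2/d^2)\sum_YP_Y(\tau)\le2\alpha n/d^2$.

\item \emph{The link job of a node with two distinct open children.}
The defects upstream of $X$ have weight $P+w(B)\le2P\le\alpha n$, and both children are in their cone. A link job has the same weight as its node. By Lemma~\ref{lem:expand}(a), the total weight is at most $P/10$.

\item \emph{The link job of a node $u$ with a closed, $0$-heavy child $y$.}
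The node $u$ is blank, and no node below $y$ is blank. So $u$ is the first blank node on at least $\mu_0(y)w(u)$ of the paths from $M$ up to $X$. There are $w(M)$ such paths in all, and each has at most one first blank node. The total weight is at most $w(M)/(Kh/4)\le4n/K$.

\item \emph{The jump job of a node $u$ that is above a blank node of level greater than $g(\lev(u))$.}
This blank node belongs to $B$. Count the pairs consisting of a path from some $b\in B$ up to $X$ and a node $u$ on that path with $g(\lev(u))<\lev(b)$. By Lemma~\ref{lem:walk}(a), there are at most $h\,w(B)$ pairs. Each node $u$ of the stated kind occurs in at least $w(u)$ pairs, and its jump job has weight $d^{-\lambda}w(u)$. The total weight is at most $d^{-\lambda}hP\le P/d$.

\item \emph{The jump job of a node $u$ that is $g(\lev(u))$-heavy.}
Count the same pairs with $M$ in place of $B$. There are at most $h\,w(M)$ pairs, and each such $u$ occurs in more than $w(u)Kh/4$ of them. The total weight is at most $d^{-\lambda}h\,w(M)/(Kh/4)\le4n/K$.
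\end{enumerate}

Suppose an unfinished job is not blocked, and consider a complete call of \textsc{Attempt} on it that starts after $\tau$. We check that the call writes the job's register. For a task, the predecessors are finished. For a link job, at most one child is open. The walk from a closed child is not cut off and meets no defect, so it returns $\none$ or a finished job. Hence $|Z|\le1$. For a jump job, the walk is not cut off and meets no blank node of level greater than $s$. Hence the condition for writing holds.

\medskip
\noindent\emph{Jobs that may not be reached.}
Call an item $v$ of $X$ \emph{bad} if no call of \textsc{Visit}$(v)$ lies within $[\tau,\tau']$, or $v$ is $0$-heavy, or there are more than $K/(4c)$ paths from $B$ to $v$. By RB2, the first condition holds for at most $3\varepsilon n$ items. There are $w(M)\le hn$ paths from $M$ to $X$ and $w(B)\le n$ paths from $B$ to $X$. So the number of bad items is at most
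\[
3\varepsilon n+4n/K+4cn/K .
\]

Suppose $v$ is not bad, and consider a call of \textsc{Visit}$(v)$ within $[\tau,\tau']$. The walks from the items that it pops are not cut off. So each node that they return is in $B$ or is $v$ itself. Expand each pointer followed into a path. The search branches only by pushing distinct children, so different iterations that return a node correspond to different paths down from $v$. Thus at most $1+K/(4c)$ iterations push children. At most $1+c+K/4\le K$ items are ever placed on the stack, so the visit ends with an empty stack.

Let $x$ be a job below $v$ that is still unfinished at $\tau'$. By Lemma~\ref{lem:sound}, when an item above $x$ is popped, the walk from it returns an item above $x$. That item is either $x$, or a node with a child above $x$. Since the stack becomes empty, the visit attempts $x$. Therefore $x$ is blocked.

\medskip
\noindent\emph{Combining the bounds.}
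Let $A$ be the set of jobs in or upstream of $X$ that are unfinished at $\tau'$ and are not blocked. We have shown that every item of $X$ above a job of $A$ is bad. The jobs of $A$ in $X$ are themselves bad items of weight 1. The rest of $A$ has weight at most $P$, so Lemma~\ref{lem:expand}(b) bounds its weight by twice the number of bad nodes. Hence $w(A)\le6\varepsilon n+8(c+1)n/K$. Adding the blocked jobs gives
\[
\Phi_X(\tau')\le\Bigl(\frac1{10}+\frac1d\Bigr)P+\Bigl(\frac{2\alpha}{d^2}+6\varepsilon+\frac{8(c+2)}K\Bigr)n
\le\frac P2+\Bigl(\frac{12}{d}+\frac{6}{100}+\frac4{100}\Bigr)\eta n
\le\frac P2+\frac{\eta n}4.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:done}
When a process returns from \textsc{Run}, every task of the slab is finished.
\end{lemma}

\begin{proof}
Take the times $\tau_0,\dots,\tau_R$ given by RB2. We show by induction on $t$ that $\Phi_X(\tau_{12t})\le\eta n_X$ for every layer $X$ of level $t$.

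If $t=1$, nothing is upstream of $X$, so $P_X=0$. Otherwise, the layers that feed $X$ have total width at most $3n_X$. By the induction hypothesis, at time $\tau_{12(t-1)}$,
\[
P_X=d\sum_{Y\text{ feeds }X}\Phi_Y\le3d\eta n_X=\alpha n_X/2 .
\]
Since $P_X$ does not increase, Lemma~\ref{lem:round} applies to all twelve rounds of stage $t$. Using $P_X\le\Phi_X$, we obtain $\Phi_X(\tau_{12t})\le2^{-12}\cdot3d\eta n_X+\eta n_X/2\le\eta n_X$.

Every task has level at most $2L$. So it is upstream of a layer $X$ of level $T=4L$, for which its weight is at least $d^{2L}>ph\ge\Phi_X(\tau_R)$. Hence it is finished at time $\tau_R$.
\end{proof}

\subsection{Work Analysis}\label{sec:work}

\begin{proof}[Proof of Lemma~\ref{lem:slab}]
Correctness follows from Lemma~\ref{lem:done}. A visit, including its attempts, makes at most $K(c+1)$ walks and $O(1)$ other steps. So every visit takes $O(h)$ steps. If the visited item has tier $j<\ell$, then all these walks start in tiers at most $j$, and each move lowers the tier. Such a visit takes $O(j+1)$ steps. A bundle of tier $j$ has at most $3h/2^j$ items. Hence an action takes
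\[
O(h)+\sum_{j<\ell}\frac{3h}{2^j}\cdot O(j+1)=O(h)
\]
steps. By RB1, the total work is $O(p(12T+\log p)\,h)=O(phL)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First suppose $p\le W$. We reduce the out-degree as in~\cite{HKP}. Let $\omega(x)$ be the number of paths in the task graph from $x$ to a sink. Since in-degrees are at most two, $\omega(x)\le W2^D$. If $x$ is not a sink, then $\omega(x)$ is the sum of $\omega(y)$ over its successors $y$.

Suppose $x$ has more than two successors. By Kraft's inequality, there is a full binary tree whose leaves are these successors, in which each leaf $y$ has depth at most $1+\log(\omega(x)/\omega(y))$. Replace the edges leaving $x$ by this tree, with $x$ at the root and dummy tasks at the other internal vertices. Doing this for every such $x$ adds at most $2W$ tasks and preserves all precedence constraints. Now all in-degrees and out-degrees are at most two. The logarithms telescope along any path, so the new depth is $D'=O(D+\log W)$.

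Group the tasks by the length of the longest path that ends at them, and split each group into rows of at most $ph$ tasks. This gives at most $3W/(ph)+D'$ rows. Divide them into slabs of $L$ consecutive rows, where the last slab may be shorter. Each process executes the slabs in order. The slabs share the $\done$ registers, and all their other registers are separate. By Lemma~\ref{lem:done} and induction, all earlier slabs are finished when the first process starts a slab. By Lemma~\ref{lem:slab}, the work is
\[
O\Bigl(\Bigl(\frac{W}{ph}+D'+L\Bigr)ph\Bigr)=O\bigl(W+p(D+\log W)\log\log p\bigr).
\]
Each register holds a constant or the name of an item, so $O(\log(W+p))$ bits suffice.

If $p>W\ge4$, split the processes into $\lceil p/W\rceil$ groups of at most $W$ processes. Each group runs its own copy of the algorithm for $W$ processes. If $W<4$, each process performs all the tasks itself.
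\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pram}]
Create a task for each processor and step. It reads two states from the previous step and writes the new state to registers of its own. This takes $O(1)$ steps, and repeating it rewrites the same values. In case (a), apply Theorem~\ref{thm:main} with $W=nS$ and $D=S$.

In case (b), the task graph depends on the input, but its out-degrees are already at most two. Splitting each step into $\lceil n/(ph)\rceil$ rows gives slabs that do not depend on the input. The algorithm uses the edges of the task graph only when it attempts a task. There, it first checks that the processor's previous task is finished, then computes the partner from that state, and then checks the partner's previous task. Lemma~\ref{lem:slab} applies unchanged to the graph determined by the input. The work is $O((S\lceil n/(ph)\rceil+L)\,ph)$, which is within the stated bound.
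\end{proof}

We finish with the lower bounds. The argument for the logarithmic term is of the kind used for Write-All in~\cite{BKRS}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that the algorithm has finite work. Every task must be performed, so the work is at least $W$. While some task has not been performed, no process can return. So the adversary can run each process in turn until its next step would perform a task that has not yet been performed. Any one of these $p$ steps could be scheduled first. Hence the predecessors of all these tasks have already been performed.

One adversary now schedules all $p$ steps and repeats. Each repetition performs at most one new task on a fixed longest path, so the work is at least $pD$.

Another adversary schedules only the steps for the task chosen by the most processes, and repeats. When $k$ tasks remain, this uses at least $p/k$ steps and performs one new task. So the work is at least $\sum_{k=1}^Wp/k=\Omega(p\log W)$. The largest of these three bounds gives (a).

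In (b), all $p$ pending steps must be for tasks of the first incomplete row. So the second adversary forces $\sum_{k=1}^np/k$ steps in each of the $S$ rows.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that asynchronous, crash-prone processes can execute a task graph without paying for a barrier at every parallel step. Using only reads and writes, $O(W+p(D+\log W)\log\log p)$ work suffices under every schedule, while every task graph requires $\Omega(W+p(D+\log W))$ work.

The remaining factor is the cost of interpreting the bit of a spine node, which takes $O(\log\log p)$ pointer moves. We do not know whether it can be removed. Our tapes and edges are not explicit, and the algorithm does not reuse registers. It would be useful to overcome both limitations.

Our results cover concurrent reads when their pattern is fixed in advance, and data-dependent reads when they are exclusive. They do not cover data-dependent concurrent reads, data-dependent writes, or tasks that are created during the execution. Whether sublogarithmic overhead is possible in these cases is open.

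\end{document}
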